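# The Plateau problem at infinity: arbitrary flux, and arbitrary genus for horizontal ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r\ge3$ nonzero vectors of $\mathbb R^3$ with zero sum are the fluxes of an Alexandrov-embedded minimal $r$-noid if and only if they are not all parallel. The surface can be taken of genus zero, and generically there are exactly $(r-2)!$ genus zero solutions. If the vectors span a plane, there is a solution of every genus.

## 1. Introduction

An *$r$-noid* is a complete connected oriented minimal immersion $X:M=\overline M\setminus\{q_1,\dots,q_r\}\to\mathbb R^3$ with finite total curvature and embedded ends. Put $\Phi=2\partial X$. The *flux* of the end $q_j$ is $F_j=-\operatorname{Res}_{q_j}\Phi\in\mathbb R^3$, so that $2\pi F_j$ is the integral of the conormal pointing towards the end. The fluxes sum to zero. The *Plateau problem at infinity*, raised by Rosenberg and by Kusner, asks which families with zero sum occur.

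The $r$-noid is *Alexandrov-embedded* if $\overline M$ bounds a compact 3-manifold $\overline\Omega$ and $X$ extends to a proper local diffeomorphism $f:\Omega=\overline\Omega\setminus\{q_j\}\to\mathbb R^3$.

**Previous results.**

* Kato, Umehara and Yamada [KUY] solved the problem in genus zero for *almost all* data, by immersed surfaces.
* Cosín and Ros [CR] classified the Alexandrov-embedded $r$-noids of genus zero with *horizontal* fluxes. They correspond to immersed polygonal discs.
* Mazet [M2] showed that the boundary of every immersed polygonal disc is also a flux polygon in *genus one*.
* Symmetric or otherwise special families of positive genus are due to Berglund and Rossman [BR] and to Kato and Muroya [KM], among others.

**New results.** For $A\subset\{1,\dots,r\}$ write $F_A=\sum_{j\in A}F_j$. Call $F$ *nonresonant* if $F_A\times F_i\neq0$ whenever $\emptyset\ne A\subsetneq\{1,\dots,r\}\setminus\{i\}$.

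**Theorem A.** *Let $r\ge3$, and let $F_1,\dots,F_r\in\mathbb R^3\setminus\{0\}$ have zero sum. The following are equivalent.*

1. *There is an Alexandrov-embedded $r$-noid with these fluxes.*
2. *There is one of genus zero.*
3. *The $F_j$ are not all parallel.*

*Up to translation there are at most $(r-2)!$ Alexandrov-embedded solutions of genus zero. If $F$ is nonresonant, there are exactly $(r-2)!$ counted with multiplicity. For almost every $F$ all multiplicities are one.*

An *immersed polygonal disc* is a compact flat disc $P$ with an orientation-preserving local isometry $Y:P\to\mathbb R^2=\mathbb C$, bounded by segments $E_i=[P_i,P_{i+1}]$, $i\in\mathbb Z/r$. Its angles are arbitrary positive numbers, and $\pi$ is allowed. Its edge vectors are $v_i=Y(P_{i+1})-Y(P_i)$.

**Theorem B.** *For every immersed polygonal disc $P$ and every $g\ge0$ there is an Alexandrov-embedded $r$-noid of genus $g$ with flux polygon $\partial P$. That is, $F_i=v_i/\pi$, reflection in a horizontal plane fixes $g+1$ circles of $\overline M$, and $q_1,\dots,q_r$ lie in cyclic order on one of them.*

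Vectors with zero sum that span a plane form a convex polygon when ordered by argument. This gives:

**Corollary C.** *Fix any $g\ge0$. A family of $r\geq3$ nonzero coplanar vectors with zero sum is the flux of an Alexandrov-embedded $r$-noid of genus $g$ if and only if the vectors are not all parallel.*

In particular, the Alexandrov-embedded problem with three ends is solved in every genus. We do not treat non-coplanar data with prescribed positive genus.

Theorem A (§§2–4) is proved by flattening the flux linearly onto a plane. Solutions persist because they are isolated zeros of a holomorphic map. They cannot degenerate because the necks that would form repel each other. Theorem B (§§5–7) is proved independently, by deforming the period map into Stieltjes' electrostatic field.

**Results we use.**

* **[CR]** (see also [M2, §1.2]). An $r$-noid with nonzero horizontal fluxes is Alexandrov-embedded if and only if it is *strongly symmetric*. This means that reflection in a horizontal plane induces an involution of $M$, whose fixed set is the preimage of the plane, and that the vertical component $N_3$ of the normal has opposite strict signs above and below the plane. The involution fixes the ends. In genus zero, these surfaces with flux $F$ correspond bijectively, up to translation, to the immersed polygonal discs with edge vectors $\pi F_j$ in some cyclic order.
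* **[MY]** Let a compact Riemannian 3-manifold have piecewise smooth, weakly mean-convex boundary with convex corners. A null-homotopic Jordan curve in the boundary bounds an embedded least-area minimal disc. The disc lies in the boundary or meets it only along the curve.
* **[BS]** A maximiser of $\int\sqrt{1-|\nabla h|^2}$ with fixed boundary values on a bounded plane domain is smooth with $|\nabla h|<1$, except along segments on which $h$ has slope one. Such segments extend to the boundary in both directions.
* **[GT]** Given $r$ complex numbers with zero sum and no vanishing proper subsum, there are, up to isomorphism, exactly $(r-2)!$ meromorphic 1-forms on the sphere with a single zero and with $r$ labelled simple poles having these residues.

## 2. Alexandrov-embedded surfaces of genus zero

In §§2–3 the genus is zero. Give $\Omega$ the flat metric induced by $f$, and orient $M$ by the inner unit normal $N$.

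Choose $R_0$ so that $X^{-1}(\{|x|\ge R_0\})$ consists of $r$ embedded ends, transverse to the spheres $|x|=R\ge R_0$. Then $|f|$ fibres $\{|f|\ge R_0\}$, which has one component for each end. A cross-section of a component is a compact surface immersed in a sphere with one embedded boundary curve, so it is a disc bounded by that curve. Hence:

**(E)** $f$ maps each component of $\{|f|\ge R_0\}$ diffeomorphically onto one side of the corresponding end.

We topologise $r$-noids by the poles and coefficients of the rational form $\Phi$.

**Lemma 1.** *Among genus zero $r$-noids with nonzero fluxes, being Alexandrov-embedded is an open and closed condition.*

*Proof.* Let $X$ be Alexandrov-embedded with principal curvatures $\pm k$, where $|k|\le\kappa$. We claim that the inner normal map embeds $M\times[0,1/\kappa)$ in $\Omega$. By (E), this holds outside a compact set. If it fails, there is a first $t<1/\kappa$ at which the parallel surface touches itself, with opposite normals. The sum of the principal curvatures of that surface with respect to $N$ is $2tk^2/(1-t^2k^2)\ge0$. By the maximum principle the two sheets coincide and are minimal. Then $k=0$ on an open set, which is impossible.

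Now take a small neighbourhood of any $r$-noid with nonzero fluxes. After fixing translations, $\kappa$ and $R_0$ can be chosen uniformly on it. Let $X',X''$ belong to it, with $X'$ Alexandrov-embedded. Add an outer collar to $\Omega'$. The result contains a tubular neighbourhood of $\partial\Omega'$ of uniform width.

The part of $X''$ in the ball of radius $R_0+1$ is a small normal graph over $X'$, so it lifts to an embedded surface in this neighbourhood. Move $\partial\Omega'$ to that surface, cut along $|f|=R_0$, and attach the $r$ regions described in (E) for the ends of $X''$. This shows that $X''$ is Alexandrov-embedded. So either all or none of the surfaces in the neighbourhood are. ∎

The use of least-area discs in the next lemma is in the spirit of [R]. Write points of $\mathbb R^3$ as $(x,x_3)$ in any orthonormal coordinates.

**Lemma 2.** *Let $X$ be Alexandrov-embedded. Let $\gamma\subset M$ be a simple closed curve along which $N_3>0$, and whose horizontal projection is an $m$-fold covering of a circle $|x|=\rho$.*

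*(i) We have $m=1$.*

*(ii) If the inner side of $\gamma$ in $M$ contains an end, the vertical component of the outward flux across $\gamma$ is positive.*

*(iii) If $M$ contains the graph of a function $u$ over a round annulus centred at $0$, with $N_3>0$, then $\max_{|x|=\rho}u$ is nondecreasing in $\rho$.*

*Proof.* For generic $x_0$, apply Morse theory to $|f-x_0|^2$. Its interior critical points are minima. Its boundary critical points have index at most one, since its Laplacian on $M$ is $4$. So $\Omega$ has the homotopy type of a graph. As $\chi(\Omega)=\frac12\chi(\overline M)=1$, it is contractible.

By [MY], applied in $\{|f|\le R\}$ for large $R$, the curve $\gamma$ bounds a stable minimal disc $D\subset\Omega$. The function $|x|^2$ is subharmonic on $D$. By Hopf's lemma, $D$ has no boundary branch point, lies inside the cylinder $|x|=\rho$, and is transverse to it. The vertical component of the normal of $D$ is therefore a Jacobi field without zeros on $\partial D$. By stability it has no zeros at all.

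So the projection of $D$ is a covering of the disc $|x|\le\rho$. This proves (i), and shows that $D$ is the graph of a function $v$.

Near $\gamma$, write $M$ as the graph of $u$. Since $\Omega$ lies above it, $v\ge u$ just inside the circle. Hence $\partial_\rho u\ge\partial_\rho v$ on the circle, and
$$\int\frac{\partial_\rho u}{\sqrt{1+|\nabla u|^2}}\ \ge\ \int\frac{\partial_\rho v}{\sqrt{1+|\nabla v|^2}}=0 .$$
Equality forces equal Cauchy data, hence $D\subset M$. This proves (ii). At a maximum point of $u$ on the circle, $\partial_\rho u\ge\partial_\rho v\ge0$. This proves (iii). ∎

Let $X_n$ be Alexandrov-embedded $r$-noids, each parametrised in any way on the Riemann sphere. After passing to a subsequence, the ends $q_j^n$ converge to points $q_j$, not necessarily distinct. There are also *scales* $\lambda_n>0$ such that $\Phi_n/\lambda_n\to\Phi\ne0$ locally uniformly off $Z=\{q_j\}$. The limit is a rational form with real residues and $\Phi\cdot\Phi=0$. Let $N$ be its Gauss map.

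**Lemma 3.** *The limit $\Phi$ has no zeros and only double poles. If $N$ is constant, $\Phi$ has exactly one pole. Otherwise its flux at each pole $p$ is a positive multiple of $N(p)$.*

*Proof.* Let $p$ be any point. Take $N(p)=e_3$ and put $k=\operatorname{ord}_p\Phi+1$. A real null vector is zero, so $k\ne0$. In a local coordinate at $p$, the horizontal part of $X=\operatorname{Re}\int\Phi$ has leading term $cz^k$. So a simple loop around $p$ covers a circle $|k|$ times. Such a loop persists on $X_n$, and Lemma 2(i) gives $|k|=1$.

If $N$ is constant, $\Phi$ is a constant vector times a 1-form without zeros, so it has one double pole.

Near a pole, $X$ is a graph $u=a\log|x|+b+o(1)$. Lemma 2(iii) passes to the limit, so $a\ge0$. If $a=0$, it gives $u\le b$. The harmonic function $X_3$ then extends across $p$ with a local maximum there. So it is constant, and so is $N$. ∎

Applied to a constant sequence, Lemma 3 shows that $N(q_j)=F_j/|F_j|$ on every nonflat Alexandrov-embedded $r$-noid of genus zero.

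## 3. Compactness

**Proposition 4.** *Let $X_n$ be Alexandrov-embedded $r$-noids of genus zero, $r\ge 3$, with fluxes $F^n\to F$ and all $F_j\neq0$. Suppose that for all $A$, $i$ and $n$,*
$$F_A=0\ \Rightarrow\ F^n_A=0,\qquad F_A\times F_i=0\ \Rightarrow\ F_A^n\times F_i^n=0. \tag{1}$$
*Then, after reparametrisation, a subsequence converges to an Alexandrov-embedded $r$-noid with flux $F$.*

*Proof.* For each ordered triple of ends, parametrise so that they are $0,1,\infty$. Pass to a subsequence along which all these parametrisations have limits as above, and all ratios of scales converge in $[0,\infty]$. Choose a triple whose scale $\lambda_n$ is of largest order, and let $\Phi$ be its limit. For $p\in Z$ put $A(p)=\{j:q_j=p\}$.

*Step 1. If $p$ is a pole of $\Phi$, then $|A(p)|=1$.*

Suppose not. In a coordinate in which $p$ is finite, let $a,b\in A(p)$ realise the diameter $d_n\to0$ of $\{q_j^n:j\in A(p)\}$. For a fixed small $s_0$, the function
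$$L_n(s)=\max_{|z-q_a^n|=s}\big|(z-q^n_a)\,\Phi_n/dz\big|$$
is convex in $\log s$ on $[2d_n,s_0]$. For fixed $s$, the limit of $L_n(s)/\lambda_n$ is comparable to $1/s$. Convexity therefore gives $L_n(2d_n)/\lambda_n\to\infty$. But $L_n(2d_n)$ is comparable to the scale of a triple $(a,b,c)$ with $c\notin A(p)$. This contradicts our choice.

*Step 2. If $p\in Z$ is not a pole, then $F_{A(p)}$ is a negative multiple of $N(p)$.*

Let $e$ be a unit vector with $e\cdot N(p)>0$. Apply Lemma 2(ii), with $e$ vertical, to a small loop around $p$. It gives $F^n_{A(p)}\cdot e<0$ for large $n$. By (1), $F_{A(p)}\ne0$. Moreover $F_{A(p)}\cdot e\le0$ for every such $e$, which proves the claim.

*Step 3. The Gauss map $N$ is not constant.*

Suppose it is. Then $\Phi$ has a single pole $q_i$. By convergent sequences of Möbius maps and rotations, arrange that $q_i^n=\infty$ and that $F_i^n$ points vertically upwards. Then $N=e_3$ and
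$$(\Phi_{n,1}+\mathrm i\Phi_{n,2})/\lambda_n\to\kappa\,dz,\qquad\kappa\ne0 .$$
Let $z_1,\dots,z_k$ be the other points of $Z$. We have $k\ge2$. By Step 2, $F_{A(z_l)}=-c_le_3$ with $c_l>0$. By (1), the vectors $F^n_{A(z_l)}$ are *exactly* vertical.

Choose $\mu_n>0$ so that, along a subsequence, $\Phi_{n,3}/\mu_n$ tends to a rational form $\eta\ne0$. It has at most a simple pole at $\infty$. Lemma 2(iii) passes to the limit and shows that $\operatorname{Re}\int\eta$ is bounded above near each $z_l$. So all poles of $\eta$ are simple. Its residue at $z_l$ is $\lim c_l/\mu_n$, so $\mu_n$ has a finite positive limit, and
$$\Phi_{n,3}\to\sum_l\frac{c_l\,dz}{z-z_l}.$$
From $\Phi_n\cdot\Phi_n=0$ we obtain
$$\lambda_n(\Phi_{n,1}-\mathrm i\Phi_{n,2})\to-\frac1\kappa\Big(\sum_l\frac{c_l}{z-z_l}\Big)^2dz .$$
The left side has zero period around each $z_l$, because $F^n_{A(z_l)}$ is vertical. Hence
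$$\sum_{m\ne l}\frac{c_m}{z_l-z_m}=0\qquad\text{for every } l.$$
This is a balancing condition of the kind used by Traizet [T]. It fails at an extreme point of the convex hull of the $z_l$.

*Step 4. Conclusion.*

By Lemma 3 and Step 1, $F_i^n/\lambda_n$ has a finite nonzero limit at a pole $q_i$. So we may take $\lambda_n=1$. A point $p\in Z$ that is not a pole would have $F_{A(p)}=0$, contradicting Step 2. Thus the $q_j$ are distinct double poles, and $\Phi$ defines an $r$-noid with flux $F$. It is Alexandrov-embedded by Lemma 1. ∎

## 4. Proof of Theorem A

**Necessity.** Suppose that all fluxes of an Alexandrov-embedded $r$-noid, of any genus, are parallel to a line. By [CR], for every direction orthogonal to the line, the surface has a symmetry plane normal to that direction. Each such plane contains the axis of the first end. So the surface is rotationally symmetric, hence a catenoid, and $r=2$.

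**A holomorphic system.** The algebraic approach goes back to [KUY]. Choose positive orthonormal frames $(a_j,b_j,F_j/|F_j|)$, locally analytic in $F$, and put $c_j=a_j-\mathrm ib_j$. Fix distinct real numbers $q_1,q_2,q_3$. For $y=(q_4,\dots,q_r,\tau_1,\dots,\tau_r)\in\mathbb C^{2r-3}$, with the $q_j$ distinct and the $\tau_j$ nonzero, set
$$\Phi=\phi\,dz,\qquad\phi=\sum_j\phi^{(j)},\qquad\phi^{(j)}=\frac{\tau_jc_j}{(z-q_j)^2}-\frac{F_j}{z-q_j}.$$
We have $c_j\cdot c_j=c_j\cdot F_j=0$ and $\sum F_j=0$. Hence $(\phi\cdot\phi)\prod(z-q_j)^2$ is a polynomial of degree at most $2r-4$. Its coefficients define a map $H_F(y)\in\mathbb C^{2r-3}$, holomorphic in $y$.

The zeros of $H_F$ for which $\Phi$ vanishes nowhere are exactly the genus zero $r$-noids with flux $F$ and $N(q_j)=F_j/|F_j|$. Let $\mathcal A(F)$ be the set of Alexandrov-embedded ones. It is open in $H_F^{-1}(0)$ by Lemma 1, and compact by Proposition 4. A compact analytic subset of $\mathbb C^{2r-3}$ is finite. Let $\deg F$ be the sum of the multiplicities of these zeros.

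An isolated zero of a holomorphic map has positive multiplicity, and the total multiplicity near it is preserved under perturbation. With Lemma 1 and Proposition 4, this gives:

**(D)** If $F^n\to F$, then $\deg F^n\ge\deg F$ for large $n$. Equality holds for large $n$ if (1) is satisfied.

**Existence.** Suppose the $F_j$ are not all parallel. Choose a unit vector $e$ that is parallel to no nonzero $F_A$ and orthogonal to no nonzero $F_A\times F_i$. Put
$$L_tx=x-(1-t)(x\cdot e)e,\qquad0\le t\le1 .$$
The relations $L_tF_A=0$ and $L_tF_A\times L_tF_i=0$ that hold are the same for all $t$, including $t=0$. By (D), $\deg L_tF$ is constant. The vectors $L_0F_j$ span a plane, so in some order they are the edges of a convex polygon. By [CR], or by Theorem B with $g=0$, we get $\deg F=\deg L_0F\ge1$.

**Horizontal solutions have multiplicity one.** Let $F$ be horizontal and $y\in\mathcal A(F)$. The reflection is then $z\mapsto\bar z$. So $\phi_1,\phi_2$ are real and $\phi_3$ is imaginary on the real axis. The kernel of $dH_F$ is spanned over $\mathbb C$ by variations $\dot y$ that preserve this symmetry. For such a variation, $\dot\phi=V'$, where
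$$V=-\sum_j\Big(\dot q_j\phi^{(j)}+\frac{\dot\tau_jc_j}{z-q_j}\Big),\qquad V'\cdot\phi=0 .$$

Since $N_{\bar z}$ is a multiple of $\phi$, the function $w=N\cdot\operatorname{Im}V$ satisfies $\Delta w+|\nabla N|^2w=0$. It is bounded, because $N\cdot\phi=0$ and $N(q_j)\cdot c_j=0$. So it is smooth on the sphere. It vanishes on the real axis, where $N$ is horizontal and $\operatorname{Im}V$ is vertical. By strong symmetry, $N_3$ is a first Dirichlet eigenfunction of the same operator on the upper half-plane. Hence $w=cN_3$ for a constant $c$.

The vector $\operatorname{Im}V-ce_3$ is therefore tangent, and equals $\operatorname{Im}(\xi\phi)$ for a complex function $\xi$. Applying $\partial_z$ and taking the product with $\phi$ gives $\xi_{\bar z}=0$. So $V-\xi\phi$ is constant, and $\xi\partial_z$ is a holomorphic vector field on the sphere with $\xi(q_j)=-\dot q_j$. It vanishes at $q_1,q_2,q_3$, hence identically. Thus $\dot y=0$.

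**The count.** The resonant data form an algebraic set of codimension two. The nonresonant data therefore form a connected dense open set, on which $\deg$ is constant by (D). We evaluate it at a horizontal nonresonant $F$. There it is the number of immersed polygonal discs with edges $v_j=\pi F_j$ in some cyclic order.

Given such a disc, identify its vertices and glue a half-infinite flat cylinder to each edge. The result is a sphere with a 1-form that has a single zero, and simple poles with periods $v_j$.

Conversely, take such a form. The maximal cylinder around the $j$-th pole is bounded by closed saddle connections parallel to $v_j$. Each has period $\pm\pi F_A$, where $A\neq\emptyset$ is the set of poles it separates from the $j$-th. Nonresonance forces $A$ to consist of all the other poles. So the boundary is a single saddle connection, of length $|v_j|$. The complement of the $r$ cylinders is an immersed polygonal disc.

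These constructions are inverse to each other, so $\deg F=(r-2)!$ by [GT]. The upper bound for resonant $F$ follows from (D).

Finally, the product of $\det dH_F$ over $\mathcal A(F)$, taken with multiplicity, is locally real analytic on the nonresonant set. It is nonzero at horizontal data, hence almost everywhere. ∎

## 5. Candidates of genus $g$

We extend Mazet's construction [M2] from one singular point to $g$ of them. We work with the conjugate function of his minimal graph, which is single-valued.

Call a smooth function $h$ on a flat surface *maximal* if $|\nabla h|<1$ and
$$\operatorname{div}(W\nabla h)=0,\qquad W=(1-|\nabla h|^2)^{-1/2}.$$
Differences of maximal functions obey the strong maximum principle. A *light segment* of direction $e$ is an open segment along which a function increases with slope one in the direction $e$. The next lemma is a form of the theory of divergence lines [M1].

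**Lemma 5.** *Let maximal functions $h_n$ converge locally uniformly to $h$. If no light segment of $h$ passes through $x$, then near $x$ the convergence is smooth and $h$ is maximal. If one does, with direction $e$, then $\nabla h_n(x)\to e$, and the segment remains light when it is prolonged within the domain.*

*Proof.* Locally, $du_n=W_n(\partial_xh_n\,dy-\partial_yh_n\,dx)$ defines a minimal graph. Its normal has vertical part $1/W_n$, and its horizontal part is $\nabla h_n$ turned by a right angle. By Heinz's curvature estimate, geodesic discs centred over $x$ subconverge after vertical translation. Their radius can be chosen locally uniformly in $x$.

By the maximum principle, the limit is either nowhere vertical or contained in a vertical plane. In the first case the convergence near $x$ is smooth. In the second, $\nabla h_n(x)$ tends to a unit vector $e$, and $h$ has a light segment of direction $e$ and definite length centred at $x$. A 1-Lipschitz function has at most one light direction at a point, so the outcome does not depend on the subsequence. ∎

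Let $\nu_i$ be the outer unit normal of $E_i$. Glue a half-strip $E_i\times[0,\infty)$ to each edge, obtaining a flat surface $\widehat P$ to which $Y$ extends. Put $\delta=\operatorname{dist}(\cdot,P)$. In a strip, write $y=\delta$ and let $s$ be the distance to the nearer side.

Let $\mathcal C$ be the space of $g$-tuples $Q$ of distinct interior points of $P$. For $Q\in\mathcal C$ put
$$Z=\{P_1,\dots,P_r,Q_1,\dots,Q_g\},\qquad D=\operatorname{int}\widehat P\setminus Z .$$

**Lemma 6.** *There is a unique 1-Lipschitz function $h$ on $\widehat P$ that is maximal on $D$ and equals $\delta$ on $\partial\widehat P\cup Z$. It is positive on $D$. For two configurations, possibly of different sizes, $\sup|h-h'|$ is at most the Hausdorff distance between $Z$ and $Z'$.*

*Proof.* The boundary values and the Lipschitz bound give $|h|\le\operatorname{dist}(\cdot,Z)$ and, in the strips,
$$y\le h\le\sqrt{y^2+s^2}. \tag{2}$$
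So $h-\delta\to0$ at infinity. Positivity, the estimate and uniqueness now follow from the maximum principle.

For existence, maximise $\int\sqrt{1-|\nabla h|^2}$ on $\{\delta\le T\}$ among 1-Lipschitz functions equal to $\delta$ on the boundary and on $Z$. By [BS], applied in small discs, a light segment of the maximiser $h_T$ has both endpoints on the boundary or in $Z$. It is then a light segment of $\delta$. So it lies inside a strip, parallel to the sides, and its lower endpoint is neither on the boundary nor in $Z$. Hence there is no light segment, and $h_T$ is maximal and nonnegative.

Let $h$ be a subsequential limit as $T\to\infty$. By Lemma 5 and $h\ge0$, a light segment of $h$ can be prolonged so that it starts on $\partial D$ and ends on $\partial D$ or at infinity. Along it, $h-\delta$ is nondecreasing and tends to zero at both ends. So it is again a light segment of $\delta$, which is impossible. ∎

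Give $D$ the conformal structure of the metric $|dY|^2-dh^2$. It is classical that $Y$ and $h$ are harmonic, and that the map $G:D\to\mathbb D$ defined by $\nabla h=2G/(1+|G|^2)$ is holomorphic for a suitable orientation.

**The map $G$ is proper.** Take polar coordinates $(\rho,\beta)$ at $p\in Z$, with $Y=Y(p)+\rho e^{\mathrm i\beta}$. The function $\varepsilon\operatorname{arsinh}(\rho/\varepsilon)$ is maximal, and for small $\varepsilon$ it is a lower barrier near $p$. So $h=\rho+O(\rho^3)$. Rescale by the distance to $\partial D$, and apply Lemma 5 using this estimate or (2). We obtain
$$\nabla h-e^{\mathrm i\beta}\to0\ \text{ as }\rho\to0,\qquad\nabla h\to\nu_i\ \text{ as }s/y\to0\text{ in the $i$-th strip.}$$
Hence $G$ is a finite branched covering. So $D$ is the interior of a compact bordered Riemann surface $S$, and $G$ is unbranched along $\partial S$. The boundary consists of a circle $C_j$ for each $Q_j$ and an outer circle $C_0$.

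**The outer circle.** The sets $\{s<\varepsilon y\}$ in the $i$-th strip are connected, and $G$ is close to $\nu_i$ on them. As $\varepsilon\to0$ they therefore shrink to a point $q_i\in C_0$. A sequence tending to any other point of $C_0$ accumulates in $\widehat P$ only at vertices. So each arc of $C_0\setminus\{q_i\}$ collapses to one vertex.

A radial segment ending at $P_i$ in a generic direction lands in $C_0\setminus\{q_k\}$, while the midline of the $i$-th strip lands at $q_i$. These $2r$ disjoint curves show that the $q_i$ are distinct and cyclically ordered, and that the arc between $q_{i-1}$ and $q_i$ collapses to $P_i$.

**Expansion at the boundary.** On the circle or arc that collapses to $p\in Z$, we have $h=0$ and $Y=Y(p)$. Both functions extend by reflection. Use the coordinate $\zeta=\beta+\mathrm i\sigma$ defined by $G=e^{\mathrm i\zeta}$, and put
$$R_p(\beta)=\partial_\sigma h|_{\sigma=0}.$$
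This is positive by Hopf's lemma. At $\sigma=0$, conformality gives $|\partial_\sigma Y|=R_p$, and $dh=\nabla h\cdot dY$ then gives $\partial_\sigma Y=R_pe^{\mathrm i\beta}$. Thus $\beta$ is the polar angle at $p$. It runs once around the circle if $p=Q_j$, and through the sector of $\widehat P$ if $p$ is a vertex. In particular, $\deg G$ does not depend on $Q$.

Analytic continuation gives
$$\partial Y_1=\cos\zeta\ \partial h,\qquad\partial Y_2=\sin\zeta\ \partial h. \tag{3}$$
A harmonic function with boundary value $0$ and normal derivative $a(\beta)$ equals $\sigma a-\sigma^3a''/6+O(\sigma^5)$. Applied to $h$ and $Y-Y(p)$, this gives $\rho-h=\sigma^3R_p/6+O(\sigma^5)$. Therefore
$$h=\rho-\frac{\rho^3}{6R_p(\beta)^2}+o(\rho^3). \tag{4}$$

**The periods.** Write $R_j=R_{Q_j}$, and define
$$\Pi_j(Q)=\int_0^{2\pi}R_j(\beta)e^{\mathrm i\beta}\,d\beta,\qquad m_j(Q)=\int_0^{2\pi}R_j(\beta)\,d\beta .$$
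The number $m_j$ is the flux of $W\nabla h$ out of $Q_j$. Up to sign, $\Pi_j$ is the period around $Q_j$ of the componentwise harmonic conjugate $Y^*$ of $Y$. It can be computed on a fixed loop, so $\Pi=(\Pi_j)$ is a continuous vector field on $\mathcal C$ by Lemmas 5 and 6.

**Lemma 7.** *If $\Pi(Q)=0$, then there is an $r$-noid as in Theorem B.*

*Proof.* The map $X=(Y^*,h)$ is single-valued, harmonic and, by (3), conformal. It extends by reflection to the double of $S$, which has genus $g$, minus the points $q_i$.

On $D$, the map $Y^*$ has the same nonzero Jacobian as $Y$, so $X$ is immersed with $N_3\ne0$. On $\partial S\setminus\{q_i\}$ it is immersed because $R_p>0$.

Near $q_i$, the function $h$ is positive, harmonic and unbounded, and it vanishes on the rest of the boundary. So $\partial h$ has a double pole, and by (3) so has $\partial X$. The end is therefore complete and embedded. Since $Y$ jumps by $v_i$ across $q_i$, the flux is $\pm v_i/\pi$, with a sign independent of $i$. Replace $Y^*$ by $-Y^*$ if necessary. The surface is strongly symmetric, hence Alexandrov-embedded by [CR]. ∎

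This settles $g=0$. From now on $g\ge1$.

## 6. The periods near the boundary of $\mathcal C$

**Lemma 8.** *Suppose that $Q_j$ is joined to another point of $Z$ by a segment of length $\ell$ whose interior lies in $\operatorname{int}P$. If $e^{\mathrm i\beta}$ makes an angle $\theta<\pi/2$ with this segment, then*
$$R_j(\beta)\le\frac{\ell}{\pi\cos^2\theta}.$$

*Proof.* Let $x\in(0,\ell)$ be arclength on the segment, and $t$ signed arclength on its perpendiculars, each prolonged until it first meets $\partial\widehat P$. This defines an open set $V\subset(0,\ell)\times\mathbb R$, to which we pull back $h$. Put $a=\ell/\pi$ and
$$b=\sqrt{t^2+a^2\sin^2(x/a)}\ \ge|t| .$$
This function is maximal, since $W\nabla b=\big(\cot(x/a),\ t/(a\sin^2(x/a))\big)$ is divergence-free.

We claim that $\limsup(h-|t|)\le0$ at $\partial V$ and at infinity. For $x\to0$ or $x\to\ell$, this follows from $h\le\operatorname{dist}(\cdot,Z)$. At infinity it follows from (2) and $\delta\le|t|$. At any other boundary point $(x,t)$, the perpendicular through $x$ meets $\partial\widehat P$ at some $t_0$ between $0$ and $t$, where $h=\delta\le|t_0|$. The Lipschitz bound along nearby perpendiculars then gives the claim.

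Also $h=0$ on $Z$. Hence $h\le b$ by the maximum principle. At $Q_j$ we have $b=\rho-\rho^3\cos^4\theta/(6a^2)+o(\rho^3)$. Comparison with (4) proves the lemma. ∎

Now consider a sequence in $\mathcal C$ that converges in $P^g$. We often omit its index $n$, and we pass to subsequences freely. Differences of points are taken after applying $Y$. We say that $Q_j$ *approaches $E_i$ tangentially* if
$$\operatorname{dist}(Q_j,E_i)\big/\operatorname{dist}(Q_j,\{P_1,\dots,P_r\})\to0 .$$

**Lemma 9.** *If some $Q_j$ tends to an interior point of an edge, then $\sum_k m_k\to\infty$.*

*Proof.* Let $h_n\to h_\infty\ge0$. No light segment passes through a zero of $h_\infty$. By Lemma 5 and the strong maximum principle, $h_\infty>0$ away from the limit of $Z$.

Take coordinates $(x,y)$ centred at the limit of $Q_j$, with the strip in $y>0$. Choose a small disc $B$ about the origin and $t>0$ with $h_n>3t$ on $\partial B$. Integration by parts gives
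$$\int_{B\cap\{h_n<3t\}}W|\nabla h_n|^2=3t\sum_{Q_k\in B}m_k .$$

On the rectangle $|x|\le t\le y\le2t$ we have $y\le h_n\le\sqrt{x^2+y^2}+o(1)$. So the rectangle lies in the domain of integration, and the mean of $1-\partial_yh_n$ over $y\in[t,2t]$ is at most $x^2/(2t^2)+o(1)$. Moreover,
$$W|\nabla h_n|^2\ge W-1\ge\big(2(1-\partial_yh_n)\big)^{-1/2}-1 .$$
By Jensen's inequality and $\int_0^t dx/x=\infty$, the integral tends to infinity. ∎

**Lemma 10.** *If $m_j\to\infty$, then $Q_j$ approaches some edge $E_i$ tangentially, and $\Pi_j/m_j\to\nu_i$.*

*Proof.* Triangulate $P$ by diagonals. We may assume that $Q_j$ stays in one closed triangle, and that the directions from $Q_j$ to its three vertices converge.

Suppose $R_j(\beta_n)\to\infty$ and $e^{\mathrm i\beta_n}\to e$. By Lemma 8, the three limit directions have nonpositive product with $e$. So one side of the triangle subtends at $Q_j$ an angle tending to $\pi$, and $e$ is its outer normal. At most one side can do so, and $Q_j$ approaches it tangentially.

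If this side were a diagonal, the third vertex of the adjacent triangle would be visible from $Q_j$ for large $n$. Its limit direction would have positive product with $e$, contradicting Lemma 8. So the side is an edge $E_i$. Thus $R_j$ stays bounded outside every neighbourhood of the direction $\nu_i$, and the lemma follows. ∎

A *cluster* is a labelled subset of $Z$ with at least two points, whose diameter divided by its distance to the rest of $Z$ tends to zero. Let $J$ be the set of indices of the $Q_j$ in it. Its *base point* $O$ is the vertex it contains, if there is one, and otherwise any one of its points.

**Lemma 11.** *Suppose that all $m_j$ are bounded. For a cluster consisting of all the points of $Z$ with a given limit $p$, and for large $n$,*
$$\sum_{j\in J}\Pi_j\cdot(Q_j-O)>0 .$$

*Proof.* Let $d=\max_{j\in J}|Q_j-O|$ be attained at $Q_k$, and let the polar angle of $Q_k$ about $O$ tend to $\theta$. The sum equals
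$$\sum_{j\in J}\int_0^{2\pi}R_j(\beta)\ e^{\mathrm i\beta}\cdot(Q_j-O)\,d\beta .$$
Where $e^{\mathrm i\beta}\cdot(Q_j-O)<-\varepsilon d$, Lemma 8 gives $R_j\le d/(\pi\varepsilon^2)$. So the negative part of the $j$-th integral is at most $\varepsilon d\,m_j+2d^2/\varepsilon^2$ for every $\varepsilon>0$. It is therefore $o(d)$. It remains to find a positive contribution of order $d$.

By Lemma 9, every point of $Z$ tends to a vertex or to an interior point of $P$. By Lemmas 5 and 6, $h_n$ converges to the solution $h_\infty$ for the limit configuration, smoothly on $D_\infty$.

The maps $G_n$ have boundedly many branch values. Choose $\beta_0$ with $|\beta_0-\theta|<\pi/4$ such that $e^{\mathrm i\beta_0}$ is not a limit of these values, not a branch value of $G_\infty$, and not one of the $\nu_i$. On a small half-disc about $\beta_0$ in the $\zeta$-plane, let $x_\infty$ be the inverse branch of $G_\infty$ that abuts $p$ at polar angle $\beta_0$. There are inverse branches $x_n$ of $G_n$ on this half-disc that converge to $x_\infty$ near one interior point.

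The functions $h_n\circ x_n$ are positive and harmonic, and vanish on the diameter. By Harnack's inequality and reflection, they converge smoothly up to the open diameter. By (3), so do the maps $Y\circ x_n$. Hence $x_n$ collapses the diameter to a point $p_n$ of the cluster, and $R_{p_n}\to R_p>0$ uniformly on a small interval $I$ about $\beta_0$.

Fix $\beta\in I$ and a large number $K$. Put $x=x_n(\beta+\mathrm i\sigma)$ with $\sigma=Kd/R_{p_n}(\beta)$. Then
$$x-p_n=Kd\,e^{\mathrm i\beta}+o(d),\qquad h_n(x)=Kd+o(d).$$
As $\sigma$ increases from this value to a small fixed one, $x_n(\beta+\mathrm i\sigma)$ is seen from $O$ in directions close to $e^{\mathrm i\beta}$. So the polar angle of $x$ is close to $\beta$, even at a vertex of large angle. Hence $x$ is joined to $Q_k$ by a segment, and $h_n(x)\le|x-Q_k|$.

Divide by $d$, let $n\to\infty$, and then let $K\to\infty$. This gives $\lim e^{\mathrm i\beta}\cdot(p_n-Q_k)/d\ge0$. Therefore
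$$\lim e^{\mathrm i\beta}\cdot(p_n-O)/d\ \ge\ \cos(\beta-\theta)\ >\ \tfrac12\qquad(\beta\in I).$$
So $p_n\ne O$, and $p_n$ is one of the $Q_j$ with $j\in J$. Its integral over $I$ is at least a positive constant times $d$. ∎

## 7. Proof of Theorem B

Let $\varphi$ be a conformal map of $P$ onto the closed unit disc. Put $w_j=\varphi(Q_j)$ and $a_i=\varphi(P_i)$, and define
$$U(Q)=\sum_{j<k}\log|w_j-w_k|+\sum_{j,i}\log|w_j-a_i| .$$
Gradients are taken in the flat metric. Let $d$ now denote the least distance between two points of $Z$. We need four facts.

* **(U1)** $|\nabla U|\le C/d$.
* **(U2)** For any cluster, $\sum_{j\in J}\nabla_jU\cdot(Q_j-O)$ has a positive limit.
* **(U3)** For a cluster of diameter $\ell$ that contains no vertex, $\ell\sum_{j\in J}\nabla_jU\to0$.
* **(U4)** If $d$ is bounded below and $Q_j$ tends to a point of $E_i$, then $\nabla_jU\cdot\nu_i$ has a positive limit.

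To prove them, note that $\varphi$ is univalent on a flat disc about any point, with radius comparable to the distance from that point to the vertices. Here we reflect across an edge if necessary. Koebe's theorem gives (U1).

For a cluster without a vertex, let $\rho$ be its distance to the rest of $Z$. By Koebe's distortion theorem, $\nabla_jU$ differs by $O(1/\rho)$ from the gradient of $\sum\log|Q_k-Q_l|$, summed over the pairs in the cluster. This gives (U3), and (U2) in this case.

At a vertex of angle $\alpha$, with flat coordinate $z$, the map $\varphi$ is a univalent function of $z^{\pi/\alpha}$. Under dilation of a cluster containing the vertex, each pair in the cluster contributes $\pi/\alpha+o(1)$ to the derivative of $U$. Every other term contributes $o(1)$. This completes (U2).

Finally, (U4) holds because $\operatorname{Re}\frac{w}{w-w'}>0$ when $|w|=1\ge|w'|$ and $w\ne w'$.

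**Proposition 12.** *The zeros of the fields $(1-t)\Pi+t\nabla U$, $0\le t\le1$, lie in a compact subset of $\mathcal C$.*

*Proof.* Suppose that a sequence of zeros leaves every compact set.

Assume first that the $m_j$ are bounded. By Lemma 9, two points of $Z$ have the same limit. Lemma 11 and (U2), applied to the cluster at that limit, give a contradiction.

So assume $m=\max m_j\to\infty$. By Lemma 10 and $|\Pi_j|\le m_j$,
$$\Pi_j/m\to\mu_j\nu_{i(j)},\qquad\mu_j\ge0,\qquad\max\mu_j=1,$$
and $Q_j$ approaches $E_{i(j)}$ tangentially whenever $\mu_j>0$. In particular $\Pi\ne0$, so $\nabla U=-\lambda\Pi$ with $\lambda=\lambda_n\ge0$. If $d$ is bounded below, this contradicts (U4).

Hence $d\to0$. By (U1), $\lambda md$ is bounded, so
$$d\,\nabla_jU\to-\mu'_j\nu_{i(j)},$$
where $\mu_j'\ge0$, and $\mu'_j=0$ unless $\mu_j>0$. Take the cluster formed by the points within distance $O(d)$ of a closest pair.

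If it contains a vertex $O$, tangential approach gives $\nu_{i(j)}\cdot(Q_j-O)=o(d)$ for every $j\in J$ with $\mu'_j>0$. If it contains no vertex, all its points with $\mu'_j>0$ approach the same edge. Then (U3) forces $\mu'_j=0$ for all $j\in J$.

In both cases $\sum_{j\in J}\nabla_jU\cdot(Q_j-O)\to0$. This contradicts (U2). ∎

So $\Pi$ and $\nabla U$ have the same total index on $\mathcal C$. We compute it following Stieltjes [S]. The index of a gradient does not depend on the metric. In the coordinates $w_j$, the Euclidean gradient of $U$ is the complex conjugate of the holomorphic map with components
$$s_j(w)=\sum_{k\ne j}\frac1{w_j-w_k}+\sum_i\frac1{w_j-a_i}.$$

Consider $s$ on all configurations in $\mathbb C\setminus\{a_i\}$. At a zero, no $w_j$ is an extreme point of the convex hull of all the $w_k$ and $a_i$. So the $w_j$ lie in the convex hull of the $a_i$, and hence in the open disc.

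Now move the $a_i$ to the real axis, keeping them distinct. The zeros stay in the convex hull. No collision occurs, because $\sum_{j\in J}(w_j-O)s_j$ would tend to the number of pairs in the colliding cluster. So the total multiplicity is unchanged.

For real $a_i$, all zeros are real. On each bounded component of the real configuration space, $U$ has negative definite Hessian and tends to $-\infty$ at the boundary. Each such component therefore contains exactly one zero, and it is simple. There are $(r-1)r\cdots(r+g-2)$ components. Complex conjugation contributes the sign $(-1)^g$, so
$$\operatorname{index}\Pi=(-1)^g\,g!\binom{g+r-2}{g}\ne0 .$$
For $g=1$ this is Mazet's degree $-(r-1)$. Thus $\Pi$ has a zero, and Lemma 7 proves Theorem B. ∎
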